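\documentclass{amsart}
\usepackage{enumerate}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\def\G{\Gamma}
\def\L{\Lambda}
\def\cn{\mathcal{N}}
\def\cC{\mathcal{C}}
\def\cT{\mathcal{T}}
\def\ve{\varepsilon}
\def\mult{\operatorname{mult}}
\def\Fix{\operatorname{Fix}}
\def\Cdim{\operatorname{Cdim}}

\title{Conformal dimension of geometrically infinite limit sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the limit set of a finitely generated, geometrically infinite Kleinian group has conformal dimension two. Thus no quasisymmetric map into a metric space lowers its Hausdorff dimension. The lower bound holds for every open piece of the conical limit set, and for groups acting on negatively pinched Hadamard manifolds of any dimension.
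\end{abstract}

\maketitle

Let $\G$ be a finitely generated Kleinian group, that is, a finitely generated discrete subgroup of $\mathrm{PSL}_2(\mathbf{C})$, and suppose that its limit set $\L(\G)$ is not the whole sphere. If $\G$ is geometrically finite, then $\L(\G)$ has Hausdorff dimension less than two by Sullivan \cite{su} and Tukia \cite{tu}. Bishop and Jones \cite{bj} proved that the dimension is two in all other cases. We are concerned with the corresponding problem for Pansu's \emph{conformal dimension} $\Cdim$, the infimum of the Hausdorff dimensions of all quasisymmetric images of a metric space \cite{pa,mt}. To our knowledge, $\Cdim\L(\G)$ has not been determined for any geometrically infinite group of this kind.

The theorem of Bishop and Jones does not decide the matter. Quasiconformal maps of the sphere preserve the class of sets of dimension two \cite{gv}, but a quasisymmetric map to a metric space can send a set of full area to a set of arbitrarily small dimension \cite{ro}. Lower bounds for conformal dimension usually come from a thick family of curves, as in Pansu \cite{pa} and Bishop and Tyson \cite{bt}, or from a thick family of Cantor sets, as in Binder, Hakobyan and Li \cite{bhl}. However, the limit set of a singly degenerate closed surface group without parabolics is a dendrite \cite{mj} of area zero \cite{bo}, and many dendrites have conformal dimension one. This holds for doubling trees of bounded turning \cite{ki}. Miller and Tian \cite{mit} showed that it also holds for the Brownian tree, whose Hausdorff dimension is two. Finally, the comparison of Eriksson-Bique \cite{eb} with the more accessible conformal Assouad dimension assumes a self-similarity which degenerate limit sets lack.

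Our first theorem solves the problem for all geometrically infinite groups. No assumption is made on parabolic elements or on the injectivity radius.

\begin{mtheorem}\label{main_a}
Let $\G$ be a finitely generated Kleinian group. If $\G$ is geometrically infinite, then every non-empty relatively open subset of $\L(\G)$ has conformal dimension two. Consequently, when $\L(\G)\neq\widehat{\mathbf{C}}$, the group $\G$ is geometrically finite if and only if $\Cdim \L(\G)<2$.
\end{mtheorem}

The proof does not use the topology of $3$-manifolds. Let $X$ be a complete simply connected Riemannian manifold with sectional curvatures in an interval $[-\kappa^2,-1]$, and give $\partial X$ a visual metric. We write $\L_c(\G)$ for the conical limit set of a discrete group $\G$ of isometries of $X$, and $b_1^{(2)}$ for the first $\ell^2$-Betti number.

\begin{mtheorem}\label{main_b}
Let $\G$ be a torsion-free, geometrically infinite, discrete group of isometries of $X$. Suppose that $\G$ is finitely generated or, more generally, an increasing union of finitely generated subgroups $\G_n$ with $\sup_n b_1^{(2)}(\G_n)<\infty$. Then every non-empty relatively open subset of $\L_c(\G)$ has conformal dimension at least two.
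\end{mtheorem}

\begin{remark}
The bound is sharp by Theorem \ref{main_a}. For the visual metric itself, Theorem \ref{main_b} is a statement about the critical exponent; compare Liu and Wang \cite{lw}, who deduce geometric finiteness from critical exponent less than one. The main difficulty here is that $\G$ does not act conformally, or even by bi-Lipschitz maps, on a general quasisymmetric image of its limit set.
\end{remark}

\begin{remark}
The more general hypothesis holds if $\mathbf{H}^3/\G$ is the complement in $\Sigma\times\mathbf{R}$ of a locally finite family of level curves, where $\Sigma$ is a closed surface. Indeed, the groups of the parts between two levels have $b_1^{(2)}=-\chi(\Sigma)$ by \cite[Theorem 4.1]{lu}. Infinitely generated groups of this type occur as geometric limits of quasi-Fuchsian groups \cite{th}.
\end{remark}

The subsets of large dimension which we construct consist of conical limit points, so the following is left open.

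\begin{problem}
Does $\L(\G)\setminus\L_c(\G)$ also have conformal dimension two for every finitely generated, geometrically infinite Kleinian group?
\end{problem}

After the preliminaries in Section \ref{S_1}, we show in Section \ref{S_2} that $X/\G$ contains infinitely many widely separated \emph{roses}. These are triples of geodesic loops which leave a point in different directions. In Section \ref{S_3}, we assume that the limit set has a quasisymmetric image of dimension less than two, and attach to each rose a function of finite energy. The energies are bounded independently of the number of roses, once the roses are given suitable weights. Section \ref{S_4} shows that each rose then contributes a definite amount to $1+b_1^{(2)}$, which is a contradiction.

Several ingredients have well-known antecedents. The Cantor set in Lemma \ref{weights} is modeled on that of Bishop and Jones \cite{bj}. The passage from Lipschitz functions at infinity to $\ell^p$-cocycles is the one used by Bourdon and Pajot \cite{bp}. Counting by von Neumann dimension follows Cheeger and Gromov \cite{cg}, and $\ell^2$-Betti numbers were related to dimensions of limit sets, in a different way, by Bowen \cite{bw}. The use of shortest arcs to escaping geodesics in Section \ref{S_2} is similar to an argument of Kapovich and Liu \cite{kl}.

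\section{Preliminaries}\label{S_1}

We fix $X$ as above and a point $o\in X$. Balls and the neighborhoods $\cn_r(\cdot)$ are closed. By the curvature bounds, any ball of radius $r$ is covered by balls of radius $r'$ whose number is bounded in terms of $X$, $r$ and $r'$. For $r'=1$ we call this bound $P(r)$.

The Gromov product $(x|y)_w=\frac12\bigl(d(w,x)+d(w,y)-d(x,y)\bigr)$ extends continuously to $x,y\in X\cup\partial X$. Put $|x|=d(o,x)$ and $(x|y)=(x|y)_o$. We use the visual metric $d_\infty(\xi,\zeta)=\exp(-(\xi|\zeta))$ of Bourdon \cite{bd}. For $\mathbf{H}^3$ it is a multiple of the chordal metric. The following properties of $\mathrm{CAT}(-1)$ spaces are standard.
\begin{enumerate}[({H}1)]
\item If $0\le t\le (y|z)_x$, then the points of $[x,y]$ and $[x,z]$ at distance $t$ from $x$ are at most $1$ apart. So each side of a triangle lies in the $1$-neighborhood of the other two.
\item $(x|z)_w\ge\min\{(x|y)_w,(y|z)_w\}-1$ for $x,y,z\in X\cup\partial X$.
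\item $(x|y)_w\le d(w,[x,y])\le (x|y)_w+1$ for distinct $x,y\in X\cup\partial X$.
\item The displacement function of an isometry $g$ is convex. If $g$ moves both ends of a segment $\sigma$ by at most $C$ and the length of $\sigma$ exceeds $2C+4$, then the midpoint $y$ of $\sigma$ satisfies $gy\in\cn_2(\sigma)$ and $y\in\cn_2(g\sigma)$.
\end{enumerate}

A \emph{chain} is a finite, infinite or bi-infinite sequence $(u_k)$ in $X$ with $d(u_k,u_{k+1})\ge100$ and $(u_{k-1}|u_{k+1})_{u_k}\le5$.

\begin{lemma}\label{chain}
In a chain, $(u_i|u_k)_{u_j}\le7$ and $d(u_i,u_{j+1})\ge d(u_i,u_j)+88$ whenever $i<j<k$. This remains true if the first step is shorter than $100$. An infinite chain converges to a point of $\partial X$.
\end{lemma}
\begin{proof}
We show $(u_i|u_{j+1})_{u_j}\le6$ by induction on $j>i$. For $j>i+1$, the induction hypothesis gives
$$(u_i|u_{j-1})_{u_j}=d(u_{j-1},u_j)-(u_i|u_j)_{u_{j-1}}\ge94,$$
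and (H2) completes the step. The distance estimate follows. By symmetry $(u_k|u_{j+1})_{u_j}\ge94$, so (H2) gives $(u_i|u_k)_{u_j}\le7$. Hence $(u_j|u_k)_{u_i}\ge d(u_i,u_j)-7$, which implies convergence.
\end{proof}

Until the proof of Theorem \ref{main_a}, $\G$ is a torsion-free discrete group of isometries of $X$, with limit set $\L$ and conical limit set $\L_c$. We take the following facts from Bowditch \cite{bow}. For $g\ne1$, the fixed set $\Fix(g)\subset\partial X$ has one or two points and is shared by all non-trivial powers of $g$. A non-trivial element which preserves $\Fix(g)$ has the same fixed set as $g$. Call two non-trivial elements \emph{independent} if their fixed sets differ. By the Margulis Lemma, there is $\mu=\mu(X)>0$ such that no point is moved at most $\mu$ by two independent elements.

Geometric finiteness is understood as in \cite{bow}. We use it only through the following extension of a theorem of Bonahon \cite{bo}.

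\begin{theorem}[Kapovich and Liu {\cite[Theorem 1.5]{kl}}]\label{KL}
The group $\G$ is geometrically infinite if and only if $X/\G$ contains a sequence of closed geodesics which leaves every compact set.
\end{theorem}

Let $\eta$ be a homeomorphism of $[0,\infty)$. An embedding $\varphi$ between metric spaces is \emph{$\eta$-quasisymmetric} if $d(x,y)\le t\,d(x,z)$ implies $d(\varphi x,\varphi y)\le\eta(t)\,d(\varphi x,\varphi z)$. Its inverse is quasisymmetric, and it extends to a quasisymmetric map of the completions \cite[Chapter 10]{he}. A metric $\rho$ on $O\subset\partial X$ is called an \emph{$\eta$-metric} if the identity between $(O,d_\infty)$ and $(O,\rho)$ is $\eta$-quasisymmetric in both directions.

For von Neumann dimension we refer to \cite[Chapter 1]{lu}. Let $U$ be a closed subspace of $\ell^2(\G)^n$ invariant under left translation, with orthogonal projection $\pi_U$. Then $\dim_\G U=\sum_{j=1}^n\|\pi_U\delta_j\|^2$, where $\delta_j$ is the unit vector at the identity in the $j$-th factor. If a bounded equivariant map $U\to U'$ has dense image, then $\dim_\G U'\le\dim_\G U$. Suppose that $\G$ is infinite and generated by $\gamma_1,\dots,\gamma_r$. Let $Z(\G)\subset\ell^2(\G)^r$ consist of the square summable tuples $(g\mapsto F(g\gamma_j)-F(g))_j$, where $F$ is any function on $\G$. This is the closed invariant subspace of $\ell^2$-cocycles, and
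\begin{equation}\label{betti}
\dim_\G Z(\G)=1+b_1^{(2)}(\G)\le r.
\end{equation}

\section{Roses}\label{S_2}

The \emph{depth} and the \emph{multiplicity} of a set $\sigma\subset X$ are
$$D(\sigma)=d(\sigma,\G o),\qquad \mult(\sigma)=\sup_{x\in X}\#\{g\in\G;\ d(x,g\sigma)\le1\}.$$
At most $P(r)\mult(\sigma)$ elements $g$ carry $\sigma$ to a set meeting a given ball of radius $r$. We say that $\sigma'$ is \emph{$k$-close} to $\sigma$ if it lies in the $k$-neighborhood of the union of $k$ translates of $\sigma$. In that case
\begin{equation}\label{close}
\mult(\sigma')\le kP(k+1)\mult(\sigma),\qquad D(\sigma')\ge D(\sigma)-k.
\end{equation}

\begin{definition}
A \emph{rose} consists of a point $x\in X$ and elements $s_1,s_2,s_3\in\G$ such that $d(x,s_jx)\ge100$ and $(s_jx|s_kx)_x\le4$ for $j\ne k$. As a subset of $X$, it is the union of the three segments $[x,s_jx]$.
\end{definition}

The aim of this section is the following proposition, which does not require finite generation.

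\begin{prop}\label{roses}
If $\G$ is geometrically infinite, then there is a number $m$ such that $\G$ has roses of multiplicity at most $m$ and of arbitrarily large depth.
\end{prop}

\subsection{Construction of roses from loops}

\begin{lemma}\label{triple}
Let $u\in X$, $t_1,t_2,t_3\in\G$ and $T=\max_{j\ne k}(t_ju|t_ku)_u$. If $d(u,t_ju)\ge2T+100$ for all $j$, then there is a rose which is $4$-close to $\bigcup_j[u,t_ju]$.
\end{lemma}
\begin{proof}
Assume that $T=(t_1u|t_2u)_u$, and let $x$, $x'$ be the points at distance $T$ from $u$ on $[u,t_1u]$, $[u,t_2u]$. By (H1), we have $d(x,x')\le1$, $(t_1u|t_ju)_x\le1$ for $j=2,3$, and $(t_2u|t_3u)_{x'}\le1$. Thus $(t_ju|t_ku)_x\le2$ for $j\ne k$. Since $d(t_jx,t_ju)=T$,
$$d(x,t_jx)\ge(t_jx|t_ju)_x\ge d(x,t_ju)-T\ge100.$$
Two applications of (H2) give $(t_jx|t_kx)_x\le4$. So $(x;t_1,t_2,t_3)$ is a rose. Finally, $[x,t_jx]\subset\cn_2([x,u]\cup[u,t_ju]\cup t_j[u,x])$.
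\end{proof}

\begin{lemma}\label{margulis}
For every $C$ there are $m(C)$ and $T(C)$, depending only on $C$ and $X$, with the following property. If $a,b\in\G$ are independent, then the set of points moved at most $C$ by both has diameter at most $T(C)$, and each of its points has multiplicity at most $m(C)$.
\end{lemma}
\begin{proof}
Let $y$ be such a point. There are at least $\mult(\{y\})$ elements $g$ with $d(y,gy)\le2$. For each of them, the points $gy$, $ga^{-1}y$, $gb^{-1}y$ lie within $C+2$ of $y$. If there were too many such elements, then two of these triples would be $\mu$-close in each coordinate. Some $c\ne1$ would then move each of $y$, $a^{-1}y$, $b^{-1}y$ by at most $\mu$. By the Margulis Lemma, $c$, $aca^{-1}$ and $bcb^{-1}$ would have the same fixed set. This forces $\Fix(a)=\Fix(c)=\Fix(b)$, a contradiction. So $m(C)$ exists.

Now let $\sigma$ be a segment joining two points of the set, with midpoint $y$. For any $n$, the elements $g=a^ib^j$ with $0\le i,j\le n$ are distinct and move every point of $\sigma$ by at most $2nC$. Suppose that the length of $\sigma$ exceeds $4nC+4$. By (H4), all the points $gy$ lie in the $2$-neighborhood of a subsegment of length $4nC+4$, which is covered by at most $4nC+6$ balls of radius $3$. Hence $(n+1)^2\le(4nC+6)P(3)m(C)$. Choose $n$ violating this inequality and put $T(C)=4nC+4$.
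\end{proof}

Put $\ell=200$. An element $g\ne1$ is \emph{short} at $y$ if $d(y,gy)\le\ell$.

\begin{lemma}\label{short}
For every $m$ there is $k=k(m,X)$ with the following property. If $a,b$ are independent, $a$ is short at $u$, and $\mult([u,bu])\le m$, then there is a rose which is $k$-close to $[u,bu]$.
\end{lemma}
\begin{proof}
Let $c$ be $a$ or $a^2$, and let $\sigma$ be the initial part of $[u,bu]$ of length $(bu|cbu)_u$. The segments $[cu,cbu]$ and $[u,cbu]$ have the same end, and their starting points are at most $2\ell$ apart. By convexity and (H1), $c$ moves the points of $\sigma$ by at most $4\ell+1\le5\ell$. Put $n=P(2)m$. If $\sigma$ were longer than $10\ell n+4$, then by (H4) the $n+1$ translates $\sigma,c\sigma,\dots,c^n\sigma$ would meet one ball of radius $2$, which is impossible. It follows that the pairwise Gromov products of $bu$, $abu$, $a^2bu$ at $u$ are at most $T_1=10\ell n+4+\ell$. If $d(u,bu)\ge L_1:=2T_1+100+2\ell$, we conclude by applying Lemma \ref{triple} to $b$, $ab$, $a^2b$.

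Suppose that $d(u,bu)<L_1$, and let $t$ range over $\{1,b,ab\}$. The three elements $tat^{-1}$ are pairwise independent. For any $q\ge0$, the element $tat^{-1}$ moves both ends of $[u,ta^qu]$, and hence all its points, by at most $C=2L_1+3\ell$. By (H1) and Lemma \ref{margulis}, the pairwise Gromov products at $u$ of the three points $ta^qu$ are at most $T(C+2)$. Take the least $q$ with
$$d(u,a^qu)\ge2T(C+2)+100+L_1+\ell.$$
Then Lemma \ref{triple} applies to the three elements $ta^q$. By the minimality of $q$, the segments $[u,ta^qu]$ lie in a ball about $u$ whose radius depends only on $m$ and $X$.
\end{proof}

\begin{lemma}\label{many}
Let $g_1,g_2,\dots$ be distinct elements with $\sup_n\mult([u,g_nu])<\infty$. Then, for some $n$ and $n'$, there is a rose which is $k$-close to $[u,g_nu]\cup[u,g_{n'}u]$, where $k$ is an absolute constant.
\end{lemma}
\begin{proof}
Passing to a subsequence, assume that $g_nu\to\xi\in\partial X$. Suppose that some $a\ne1$ fixes $\xi$. Then its displacement is bounded on the ray $[u,\xi)$. Applying (H4) to powers of $a$, we find balls of radius $2$ which meet arbitrarily many translates of this ray. The segments $[u,g_nu]$ converge to the ray, so their multiplicities are unbounded, a contradiction.

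Now take $a=g_{n'}\ne1$. The points $\xi$, $a\xi$, $a^2\xi$ are distinct, so the pairwise Gromov products of $g_nu$, $ag_nu$, $a^2g_nu$ at $u$ stay bounded as $n\to\infty$. Apply Lemma \ref{triple} to $g_n$, $ag_n$, $a^2g_n$ for large $n$.
\end{proof}

\subsection{Proof of Proposition \ref{roses}}

In this proof, `bounded' means bounded by a constant depending only on $X$. Fix $t>0$. By \eqref{close}, it suffices to meet the hypotheses of Lemma \ref{short} or Lemma \ref{many} with segments of bounded multiplicity whose depth is at least $t$ minus a bounded amount. Theorem \ref{KL} provides axes $\lambda_n$ of loxodromic elements with $t<D(\lambda_n)\to\infty$.

\medskip
{\bf Step 1.} We show that either Lemma \ref{short} applies as required, or for each $n$ there are a point $y_n\in\lambda_n$ and a loxodromic element $g_n$ such that
\begin{enumerate}[\rm (a)]
\item the axis of $g_n$ meets $\cn_{10}(\lambda_n)$;
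\item either $g_n$ is short at $y_n$, or $[y_n,g_ny_n]$ lies in $\cn_2(\lambda_n)$ and has bounded multiplicity.
\end{enumerate}

Let $\gamma$ generate the stabilizer of $\lambda=\lambda_n$. If $\gamma$ is short on $\lambda$, take $g_n=\gamma$. Assume that it is not. If no element is short at any point of $\lambda$, put $\sigma=\lambda$. Otherwise some $a$ is short at a point $y\in\lambda$. It is independent of $\gamma$, and hence of $\gamma a\gamma^{-1}$, which is short at $\gamma y$. By periodicity and discreteness, there is then a shortest segment $\sigma=[y,z]\subset\lambda$ for which independent elements $a$, $b$ are short at $y$, $z$ respectively. No element is short at an interior point of $\sigma$, since it would be independent of $a$ or of $b$.

If $\sigma$ is a point, its multiplicity is bounded by Lemma \ref{margulis}. If $d(g\sigma,\sigma)>2$ for all $g\ne1$, then $\sigma\ne\lambda$ and $\mult(\sigma)=1$. In both cases Lemma \ref{short} applies at $y$, because $[y,by]\subset\cn_{\ell+2}(\sigma\cup b\sigma)$.

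In the remaining case, every $g\ne1$ moves every point of $\sigma$ by at least $\ell$, and there are $y',z'\in\sigma$ and $g\ne1$ with $d(gy',z')\le2$. The infimum of $d(y',z')$ over such triples is at least $\ell-2$. Choose a triple for which $d(y',z')$ is less than twice the infimum. Each half of $[y',z']$ has multiplicity one. Hence $[y',gy']\subset\cn_2([y',z'])$ has bounded multiplicity.

Let $p$ be the midpoint of $[y',gy']$. Then $d(p,gp)\ge\ell-4$. By (H1), this forces
$$(g^{-1}y'|gy')_{y'}\le\tfrac12d(y',gy')-40,$$
for otherwise $d(g^{-1}p,p)\le81$. Consequently $(gp|gy')_p\ge40$ and $(g^{-1}p|y')_p\ge40$. Since $(y'|gy')_p=0$, we get $(g^{-1}p|gp)_p\le2$ from (H2). So $(g^kp)_{k\in\mathbf{Z}}$ is a chain. By Lemma \ref{chain} and (H3), $g$ is loxodromic and its axis passes within $8$ of $p$. Take $y_n=y'$ and $g_n=g$.

\medskip
{\bf Step 2.} By (a), we may pass to a subsequence for which the axes of the $g_n$ project to distinct closed geodesics. Translating $y_n$ and conjugating $g_n$, we arrange that $|y_n|=D(y_n)$. Then $D(y)=|y|$ for all $y\in[o,y_n]$.

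If an element with the same axis as $g_n$ is short somewhere on $[o,y_n]$, replace $y_n$ by the first such point and $g_n$ by that element. We still have $|y_n|\to\infty$, since only finitely many conjugacy classes contain an element which is short in a given ball. We may therefore assume that $D([y_n,g_ny_n])>t$ for all $n$.

Let $p_n$ be the last point of $[o,y_n]$ at which either $|p_n|=t$ or some element independent of $g_n$ is short. Suppose that $p_n\ne y_n$. Then no element is short in the interior of $[p_n,y_n]$. If $y,z\in[p_n,y_n]$ and $d(gy,z)\le2$, then $d(y,z)=|D(y)-D(z)|\le2$, so $d(y,gy)\le4$ and $g=1$. Thus $\mult([p_n,y_n])=1$. If $p_n=y_n$, the multiplicity of this point is bounded by (b) and Lemma \ref{margulis}. In either case $[y_n,g_ny_n]$ has bounded multiplicity as well. Therefore
$$[p_n,g_np_n]\subset\cn_2\bigl([p_n,y_n]\cup[y_n,g_ny_n]\cup g_n[p_n,y_n]\bigr)$$
has bounded multiplicity and depth at least $t-2$.

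If, for some $n$, an element independent of $g_n$ is short at $p_n$, then Lemma \ref{short} applies. Otherwise $|p_n|=t$ for all $n$, and infinitely many $p_n$ lie within $1$ of a point $u$. For these $n$ we have $[u,g_nu]\subset\cn_1([p_n,g_np_n])$, and Lemma \ref{many} applies. \qed

\section{Weights and test functions}\label{S_3}

Let $(x_i;s_{i1},s_{i2},s_{i3})$, $i\in I=\{1,\dots,N\}$, be roses. They define a directed graph with vertex set $V=I\times\G$ and edge set $E=I\times\{1,2,3\}\times\G$, where the edge $(i,j,g)$ goes from $(i,g)$ to $(i,gs_{ij})$. We call $i$ the \emph{type} of this edge. The group $\G$ acts freely on the left. In metric statements, the vertex $(i,g)$ stands for the point $gx_i$. For an edge $e$ from $u$ to $v$, we write $e=(u,v)$ and $[e]=[u,v]$.

The edge $(u,v)$ \emph{leads away from} $z\in X$ if $(z|v)_u\le5$. By (H2), at least two of the three edges starting at $u$ lead away from any given point. For each edge $(u,v)$, choose equivariantly two \emph{successors} which start at $v$ and lead away from $u$. A \emph{path} is a sequence of edges in which each is a successor of the preceding one. The vertices of a path form a chain. So do the vertices of two paths which begin with distinct edges at the same vertex, when one of them is reversed.

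For a function $F$ on $V$, put $dF(e)=F(v)-F(u)$. Call $F$ a \emph{Dirichlet function} if $\sum_{g\in\G}|F(gu)-F(gv)|^2<\infty$ for all $u,v\in V$, whether or not they are joined in the graph. For a function $h$ on $I$, we write $h(e)$ for its value at the type of $e$.

The next proposition is the core of the paper. Its constants do not depend on $N$.

\begin{prop}\label{key}
Given $\eta$, $m$ and $0<s<2$, there are constants $R$ and $C_1$, depending only on these data and $X$, with the following property. Let $\rho$ be an $\eta$-metric on a non-empty open subset $O$ of $\L$ such that $\dim_H(O\cap\L_c,\rho)<s$. Suppose that the $N$ roses have multiplicity at most $m$, and that their $\G$-orbits are more than $R$ apart. Then there is a function $h:I\to(0,\infty)$, and for each $i\in I$ there are a Dirichlet function $F_i$ and edges $e_i,\bar e_i$ of type $i$ with the same initial vertex, such that
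\begin{enumerate}[\rm (i)]
\item $\sum_{f\in E}h(f)|dF_i(f)|^2\le C_1h(i)$;
\item at the last vertex of every sufficiently long path, $F_i=0$ if the path begins with $e_i$, and $F_i=1$ if it begins with $\bar e_i$.
\end{enumerate}
\end{prop}

We work under these hypotheses for the rest of the section. A constant is \emph{uniform} if it depends only on $X,\eta,m,s$, and $C$ denotes various uniform constants. The value of $R$ is chosen at the end. Until then we use only $R\ge2$, which ensures that a ball of radius $r$ meets $[e]$ for at most $3mP(r)$ edges $e$.

\subsection{Edges seen from infinity}

The \emph{shadow} of a vertex $u$ is $S(u)=\{\xi\in\L;\ (\xi|u)\ge|u|-7\}$. By (H2),
\begin{equation}\label{shadow}
(\xi|\zeta)\ge(u|v)-9\qquad\text{for }\xi\in S(u),\ \zeta\in S(v).
\end{equation}
Suppose that an infinite path with vertices $u_0,u_1,\dots$ begins with an edge leading away from $o$. Lemma \ref{chain}, applied to $o,u_0,u_1,\dots$, shows that $|u_n|\ge|u_0|+88n$ and that the endpoint of the path lies in every $S(u_n)$. In particular shadows are non-empty. We choose a point $\xi_u\in S(u)$ for each vertex $u$. This choice and those which follow are not equivariant.

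For $e=(u,v)$, put $|e|=(u|v)$, and let $y_e$ be the point of $[o,u]$ with $|y_e|=|e|$. It lies within $1$ of $[e]$. Choose an edge $\bar e\ne e$ which starts at $u$ and leads away from $o$. Let $A_e$ and $B_e$ be the sets of endpoints of the infinite paths beginning with $\bar e$ and with $e$ respectively. Then $A_e\subset S(u)$. Every edge has a successor leading away from $o$. Hence $B_e$ meets the shadow of the last vertex of any finite path beginning with $e$.

Let $\xi\in A_e$ and $\zeta\in B_e$. They are the ends of a chain through $u$ and $v$. So the geodesic joining them passes within $8$ of $u$ and of $v$, and hence within $9$ of $y_e$. Thus
\begin{equation}\label{apart}
(\xi|\zeta)\le|e|+9.
\end{equation}
Choose $z_e\in A_e$ and $z_e^*\in B_e\cap S(v)$, and put $r_e=d_\infty(z_e,z_e^*)$. Then
\begin{equation}\label{radius}
\exp(-|e|-9)\le r_e\le\exp(-|e|+9),\qquad (z_e|y_e)\ge|e|-8.
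\end{equation}

Put $K=6\eta(\exp18)\ge6$ and $Q=\max\{\exp18,\,2\eta(4K)\}$. An edge $e$ is \emph{inner} if $O$ contains all points $\xi\in\L$ with $d_\infty(\xi,z_e)\le Qr_e$. There are inner edges of every type: if $g_no$ tends to a point of $O$, then $(i,1,g_n)$ is inner for large $n$. For an inner edge $e$, define
$$w_e=\rho(z_e,z_e^*),\qquad O_e=\{\xi\in O;\ \rho(\xi,z_e)\le4Kw_e\}.$$
By \eqref{shadow}, a point of $A_e$ is within $\exp(9-|e|)$ of both $z_e$ and $z_e^*$. So $A_e\subset O$, and quasisymmetry together with \eqref{apart} gives
\begin{equation}\label{separate}
\rho(\xi,z_e)\le Kw_e,\qquad \rho(\xi,\zeta)\ge3w_e/K\qquad\text{for }\xi\in A_e,\ \zeta\in B_e\cap O.
\end{equation}
Every $\xi\in O_e$ satisfies $d_\infty(\xi,z_e)\le Qr_e/2$. In particular $O_e$ is compact. In each of the two metrics, one of $z_e,z_e^*$ is at least half their mutual distance away from $\xi$. Comparing with that point, we obtain for $\xi\in O_e$ and $\zeta\in O$
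\begin{equation}\label{modulus}
\frac{\rho(\xi,\zeta)}{w_e}\le(4K+1)\,\eta\Bigl(\frac{2d_\infty(\xi,\zeta)}{r_e}\Bigr),\qquad
\frac{d_\infty(\xi,\zeta)}{r_e}\le Q\,\eta\Bigl(\frac{2\rho(\xi,\zeta)}{w_e}\Bigr).
\end{equation}

For an integer $k\ge1$, let $\cC_k(e)$ be the set of inner edges $f$, of any type, with
$$2^{-k-1}<w_f/w_e\le2^{-k},\qquad \rho(z_f,z_e)\le2Kw_e.$$
These are the \emph{children} of $e$ of \emph{level} $k$. They satisfy $O_f\subset O_e$. By \eqref{radius} and the second inequality of \eqref{modulus},
\begin{equation}\label{level}
\text{the level of a child $f$ of $e$ is bounded above in terms of $|f|-|e|$.}
\end{equation}
Similarly, the first inequality bounds $|f|-|e|$ above in terms of the level, so each $\cC_k(e)$ is finite.

\begin{lemma}\label{child}
There is a uniform $\ve>0$ with the following property. Let $e$ be inner, and let $\xi\in O$ satisfy $\rho(\xi,z_e)\le(K+1)w_e$.
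\begin{enumerate}[\rm (a)]
\item If $\zeta\in\L$ and $d_\infty(\xi,\zeta)\le2\ve r_e$, then $\zeta\in O$ and $\rho(\xi,\zeta)\le w_e/K$.
\item If an edge $f$ has $r_f\le\ve r_e$ and $d_\infty(\xi,z_f)\le\ve r_e$, then $f$ is a child of $e$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $\ve$ with $(Q+2)\ve\le Q/2$ and $(4K+1)\eta(4\ve)\le1/K$. The first condition ensures that $\zeta\in O$ and that $f$ is inner. Then (a) follows from \eqref{modulus}. Applying (a) to $z_f$ and $z_f^*$, we get $w_f\le w_e/2$ and $\rho(z_f,z_e)\le2Kw_e$.
\end{proof}

\begin{lemma}\label{overlap}
There is a uniform integer $m_1$ such that, for each inner edge $e$, at most $m_1$ inner edges $f$ satisfy $1/2\le w_f/w_e\le2$ and $\rho(z_f,z_e)\le20Kw_e$.
\end{lemma}
\begin{proof}
By quasisymmetry, $z_f$ and $z_f^*$ are within $Cr_e$ of $z_e$ in the metric $d_\infty$. The same holds with $e$ and $f$ exchanged. By \eqref{radius} and (H2), $\bigl||e|-|f|\bigr|\le C$ and $(y_e|y_f)\ge|e|-C$. So $[f]$ meets a ball of uniform radius about $y_e$.
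\end{proof}

\begin{lemma}\label{types}
There is $L_0$, depending on the roses, such that every inner edge has a child of each type of level at most $L_0$.
\end{lemma}
\begin{proof}
Let $\Delta$ be the diameter of the union of the $N$ roses in $X$. For an inner edge $e$, let $u_0,u_1,\dots$ be the vertices of a path which begins with $\bar e$ and ends at $z_e$. Then
$$|e|+88n\le|u_n|\le|e|+(n+1)\Delta.$$
Write $u_n=(i,g)$, and for a given type $j$ put $f=(j,1,g)$. Both ends of $f$ lie within $\Delta$ of $u_n$. Hence $\bigl||f|-|u_n|\bigr|\le2\Delta$, and $(z_f|z_e)\ge|u_n|-\Delta-9$ by \eqref{shadow}. For a large $n$ independent of $e$, Lemma \ref{child}\,(b) with $\xi=z_e$ shows that $f$ is a child of $e$. Its level is bounded independently of $e$ by \eqref{level}.
\end{proof}

\subsection{Choice of weights}

We now use the assumption on the dimension. The argument is a nonlinear form of the Perron--Frobenius alternative. Put $A=4m_1$ and $c=2^{-L_0s}$. The constant $A$ is uniform, while $c$ is not.

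\begin{lemma}\label{weights}
For each integer $L\ge L_0$ there is a function $h_L:I\to[1,A/c]$ with the following property. For each $i\in I$, some inner edge $e$ of type $i$ satisfies
$$\sum_{f\in\cC_k(e)}h_L(f)\le2A\,2^{ks}h_L(i)\qquad\text{for }1\le k\le L.$$
\end{lemma}
\begin{proof}
For a positive function $h$ on $I$, define
$$\cT h(i)=\inf_e\ \max_{1\le k\le L}\ 2^{-ks}\sum_{f\in\cC_k(e)}h(f),$$
where $e$ ranges over the inner edges of type $i$. The operator $\cT$ is finite, monotone and positively homogeneous. By Lemma \ref{types}, $\cT h(i)\ge c\max h$ for every $i$.

We claim that no positive $h$ satisfies $\cT h\ge Ah$. Suppose that one does. Then each inner edge $e$ has a level $k\le L$ with $\sum_{f\in\cC_k(e)}h(f)\ge A2^{ks}h(e)$. By Lemma \ref{overlap}, $\cC_k(e)$ splits into $m_1$ classes, in each of which the points $z_f$ are more than $10K2^{-k}w_e$ apart for $\rho$. Let $\cC(e)$ be a class of the largest total weight. Since $A/m_1=4\ge2^s$,
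\begin{equation}\label{mass}
\sum_{f\in\cC(e)}w_f^s\,h(f)\ge w_e^s\,h(e).
\end{equation}
The sets $O_f$, $f\in\cC(e)$, lie in $O_e$ and are at least $2^{-L}w_e$ apart.

Start from one inner edge $e_0$ and iterate $e\mapsto\cC(e)$. The resulting nested sets $O_e$ define a non-empty compact set $Y\subset O$. Give $O_{e_0}$ the mass $w_{e_0}^sh(e_0)$, and divide the mass of each $O_e$ among the $O_f$, $f\in\cC(e)$, in proportion to $w_f^sh(f)$. By \eqref{mass}, this defines a measure $\nu$ on $Y$ with $\nu(O_e)\le w_e^sh(e)$ for all edges in the construction. In particular $\nu$ has no atoms. A Borel set $Y'\subset Y$ with more than one point lies in a last set $O_e$ of the construction, and meets $O_f$ for two edges $f\in\cC(e)$. Its $\rho$-diameter is therefore at least $2^{-L}w_e$, and
$$\nu(Y')\le2^{Ls}(\max h)(\operatorname{diam}_\rho Y')^s.$$
Thus $\dim_H(Y,\rho)\ge s$.

On the other hand, a point $\xi\in Y$ lies in $O_e$ for infinitely many edges $e$. For each of them, $(\xi|y_e)\ge|e|-C$ by \eqref{radius}. So the ray $[o,\xi)$ passes within a uniform distance of the points $y_e$. These points tend to infinity and stay at bounded distance from $\G o$. Hence $Y\subset O\cap\L_c$, contrary to $\dim_H(O\cap\L_c,\rho)<s$. This proves the claim.

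Now put $h^0=1$ and $h^{n+1}=\max\{1,\cT h^n/A\}$. This sequence is non-decreasing. If $\max h^n\ge A/c$ for some $n$, then $h^{n+1}=\cT h^n/A$, so that $\cT h^{n+1}\ge\cT h^n=Ah^{n+1}$. The claim excludes this. Hence $h^n$ increases to a function $h_L$ with values in $[1,A/c]$. For any $\lambda>1$ and large $n$ we have $h_L\le\lambda h^n$, and therefore $\cT h_L\le\lambda\cT h^n\le\lambda Ah_L$. So $\cT h_L\le Ah_L$, which gives the lemma.
\end{proof}

\subsection{Test functions}

Let $\chi:[0,\infty)\to[0,1]$ be the $1$-Lipschitz function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For an inner edge $e$, define $F_e:V\to[0,1]$ by
$$F_e(u)=\begin{cases}\chi\bigl(K\rho(\xi_u,A_e)/w_e\bigr)&\text{if }|u|\ge|e|\text{ and }\xi_u\in O,\\ 0&\text{otherwise.}\end{cases}$$
If $F_e(u)\ne0$, then $\rho(\xi_u,A_e)<2w_e/K$, and
\begin{equation}\label{support}
\rho(\xi_u,z_e)\le(K+1)w_e,\qquad (u|y_e)\ge|e|-C.
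\end{equation}
The first inequality comes from \eqref{separate}. The second follows from \eqref{radius} and (H2), applied along the sequence $u,\xi_u,z_e,y_e$.

\begin{lemma}\label{values}
There is a uniform $n_0$ with the following property. Let $e$ be inner and let $u_0,\dots,u_n$ be the vertices of a path, with $n\ge n_0$. Then $F_e(u_n)=1$ if the path begins with $\bar e$, and $F_e(u_n)=0$ if it begins with $e$.
\end{lemma}
\begin{proof}
By \eqref{shadow} and \eqref{radius}, the $d_\infty$-diameter of $S(u_n)$ is at most $2\ve r_e$ once $|u_n|-|e|$ exceeds a uniform constant.

If the path begins with $\bar e$, then $|u_n|\ge|e|+88n$ and $S(u_n)$ meets $A_e$. For large $n$, Lemma \ref{child}\,(a) gives $\xi_{u_n}\in O$ and $\rho(\xi_{u_n},A_e)\le w_e/K$. So $F_e(u_n)=1$.

Suppose that the path begins with $e$ and that $F_e(u_n)\ne0$. By (H3) and Lemma \ref{chain},
$$d(u_n,y_e)\ge(u_0|u_1)_{u_n}-1\ge88(n-1)-8.$$
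With \eqref{support}, this gives $|u_n|\ge|e|+88n-C$. Take $\zeta\in B_e\cap S(u_n)$. For large $n$, Lemma \ref{child}\,(a) gives $\zeta\in O$ and $\rho(\xi_{u_n},\zeta)\le w_e/K$. Then $\rho(\zeta,A_e)<3w_e/K$, which contradicts \eqref{separate}.
\end{proof}

\begin{lemma}\label{osc}
For each $t\ge0$ there are $R_t$ and $K_t$, depending only on $t$ and the uniform data, with the following property. Let $e$ be inner, let $f$ be an edge with $d([f],y_e)>R_t$, and let $u,v$ be vertices in $\cn_t([f])$ with $F_e(u)\ne F_e(v)$. Then $f\in\cC_k(e)$ for some $k$, and $|F_e(u)-F_e(v)|\le K_t2^{-k}$.
\end{lemma}
\begin{proof}
We write $C_t$ for constants depending only on $t$ and the uniform data. Assume that $F_e(u)\ne0$, and take $p\in[f]$ within $t$ of $u$. By \eqref{support} and (H1), the segment $[o,p]$ contains a point $y$ within $C_t$ of $y_e$. By (H1) and (H3), the points of $[o,p]$ at distance at least $|f|$ from $o$ lie in $\cn_3([f])$. If $R_t$ is large, $y$ precedes all these points by at least $R_t-C_t$. Therefore
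\begin{equation}\label{deep}
|f|\ge|e|+R_t-C_t.
\end{equation}
In particular $|v|\ge|f|-t\ge|e|$ for large $R_t$.

Let $u'$ be the initial vertex of $f$. Every $q\in[f]$ satisfies $(q|u')\ge|f|$, so $(u|u')$ and $(v|u')$ are at least $|f|-t$. By \eqref{shadow} and \eqref{radius}, both $\xi_u$ and $\xi_v$ lie within $\exp(t+18)r_f$ of $z_f$. By \eqref{deep}, this is at most $\ve r_e$ if $R_t$ is large. Lemma \ref{child} with $\xi=\xi_u$ then shows that $\xi_v\in O$ and that $f\in\cC_k(e)$ for some $k$. Hence
$$|F_e(u)-F_e(v)|\le K\rho(\xi_u,\xi_v)/w_e\le2K\eta(\exp(t+18))\,w_f/w_e,$$
which is the required estimate.
\end{proof}

Lemma \ref{weights} controls only finitely many levels at a time. To control all of them, we translate the chosen edges to a fixed position and pass to a limit.

\begin{proof}[Proof of Proposition \ref{key}]
Put $R=R_0+2$, with $R_0$ from Lemma \ref{osc}. For $L\ge L_0$ and $i\in I$, let $e_{L,i}=(i,j,g_{L,i})$ be an edge given by Lemma \ref{weights}, and define $F_{L,i}(u)=F_{e_{L,i}}(g_{L,i}u)$. Pass to a sequence $L\to\infty$ along which, for every $i$, the edges
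$$e_i=g_{L,i}^{-1}e_{L,i},\qquad \bar e_i=g_{L,i}^{-1}\,\overline{e_{L,i}}$$
are constant, $F_{L,i}$ converges pointwise to a function $F_i$, and $h_L$ converges to a function $h:I\to[1,A/c]$. Since $\G$ carries paths to paths, (ii) follows from Lemma \ref{values}.

Fix $i$ and $t\ge0$, and abbreviate $e=e_{L,i}$ and $g=g_{L,i}$. Let $E'\subset E$ be finite, and for each $f\in E'$ let $u_f,v_f$ be vertices in $\cn_t([f])$. For $f\in E'$, the number $|gf|-|ge_i|$ is bounded independently of $L$. By \eqref{level}, when $L$ is large, every edge of $gE'$ which is a child of $e$ has level at most $L$. Lemmas \ref{osc} and \ref{weights} then give
\begin{multline}\label{energy}
\sum_{f\in E'}h_L(f)\,|F_{L,i}(u_f)-F_{L,i}(v_f)|^2\\
\le\sum_{d([f],y_e)\le R_t}h_L(f)\ +\ 2AK_t^2\,h_L(i)\sum_{k\ge1}2^{-k(2-s)}.
\end{multline}
The last series converges because $s<2$. The first sum on the right has at most $3mP(R_t)$ terms.

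Take $t=0$, and let $u_f,v_f$ be the ends of $f$. By the choice of $R$, every edge in the first sum on the right has type $i$. So the right side is at most $C_1h_L(i)$ with $C_1$ uniform. Letting $L\to\infty$ and then exhausting $E$, we obtain (i).

Finally, let $u,v\in V$. Choose an edge $f_0$ and a number $t$ with $u,v\in\cn_t([f_0])$. Apply \eqref{energy} to finite subsets of $\G f_0$, with $(u_f,v_f)=(\gamma u,\gamma v)$ for $f=\gamma f_0$. Since $1\le h_L\le A/c$, the resulting bound is independent of $L$ and $E'$. Hence $\sum_\gamma|F_i(\gamma u)-F_i(\gamma v)|^2<\infty$, and $F_i$ is a Dirichlet function.
\end{proof}

\section{Proofs of Theorems \ref{main_a} and \ref{main_b}}\label{S_4}

\begin{prop}\label{count}
In the situation of Proposition \ref{key}, suppose that $\G$ is finitely generated. Then $N\le C_2\bigl(1+b_1^{(2)}(\G)\bigr)$, where $C_2$ depends only on $X,\eta,m,s$.
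\end{prop}
\begin{proof}
We work in $\ell^2(E)=\ell^2(\G)^{3N}$, with unit vectors $\delta_f$, $f\in E$. Let $W$ be the orthogonal complement of $\{\sqrt h\,dF;\ F\in\ell^2(V)\}$.

An element of $Z(\G)$ determines a function $G$ on $\G$ up to a constant. Extend it to $V$ by $\widetilde G(i,g)=G(g)$. Writing the $s_{ij}$ as words in the generators, we see that $G\mapsto\pi_W(\sqrt h\,d\widetilde G)$ is a bounded equivariant map from $Z(\G)$ to $W$. Let $U$ be the closure of its image. By \eqref{betti},
\begin{equation}\label{upper}
\dim_\G U\le1+b_1^{(2)}(\G).
\end{equation}
If $F$ is a Dirichlet function, then $G=F(1,\cdot)$ defines an element of $Z(\G)$, and $F-\widetilde G\in\ell^2(V)$. Hence $\pi_W(\sqrt h\,dF)\in U$.

For an edge $e$, there are $2^n$ paths with $n+1$ edges which begin with $e$. Their last vertices are distinct, because any two of them are the ends of a chain. Let $\phi_{e,n}$ be the average of the vectors $\delta_f$ over the last edges $f$ of these paths. Then $\|\phi_{e,n}\|=2^{-n/2}$. Put
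$$\theta_i=\sum_{n\ge0}(\phi_{\bar e_i,n}-\phi_{e_i,n})\in\ell^2(E).$$
For any $F$, the pairing of $dF$ with $\phi_{e,0}+\dots+\phi_{e,n}$ telescopes. It equals the average of $F$ over the last vertices of the $2^n$ paths, minus the value of $F$ at the initial vertex of $e$. It follows that $\langle dF,\theta_i\rangle=0$ if $F$ has finite support, and hence if $F\in\ell^2(V)$. It also follows from Proposition \ref{key}\,(ii) that $\langle dF_i,\theta_i\rangle=1$.

The vector $\theta_i$ is supported on edges of type $i$, where $h$ is constant. So $\theta_i\in W$, and Proposition \ref{key}\,(i) gives
$$\sqrt{h(i)}=\langle\sqrt h\,dF_i,\theta_i\rangle=\langle\pi_W(\sqrt h\,dF_i),\pi_U\theta_i\rangle\le\sqrt{C_1h(i)}\,\|\pi_U\theta_i\|.$$
The weight cancels, and $\|\pi_U\theta_i\|\ge C_1^{-1/2}$.

Put $\tau_i=\max_j\|\pi_U\delta_{(i,j,1)}\|$. By equivariance, $\|\pi_U\delta_f\|\le\tau_i$ for every edge $f$ of type $i$. Therefore, for any $n$,
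$$C_1^{-1/2}\le2(n+1)\tau_i+2\sum_{k>n}2^{-k/2}.$$
Choose $n$, depending only on $C_1$, so that the last term is at most $C_1^{-1/2}/2$. Then $\tau_i^2\ge1/C_2$ with $C_2=16(n+1)^2C_1$. Thus $\dim_\G U\ge\sum_i\tau_i^2\ge N/C_2$, and \eqref{upper} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main_b}]
By Theorem \ref{KL}, $\G$ is non-elementary. So the loxodromic fixed points, which are conical, are dense in $\L$. Suppose that $O\subset\L$ is non-empty and open, and that $O\cap\L_c$ has a quasisymmetric image of Hausdorff dimension less than some $s<2$. Extend the map to the completion and pull back the metric. For some $\eta$, this gives an $\eta$-metric $\rho$ on $O$ with $\dim_H(O\cap\L_c,\rho)<s$.

Take $m$ from Proposition \ref{roses}, and then $R$ and $C_2$ from Propositions \ref{key} and \ref{count}. Given $N$, choose $N$ roses of multiplicity at most $m$ successively, so that the depth of each exceeds the depth of every point of the earlier ones by more than $R$. Their $\G$-orbits are then more than $R$ apart.

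If $\G$ is finitely generated, put $\G_n=\G$. For large $n$, the group $\G_n$ contains the $3N$ elements defining the roses, and its limit set meets $O$. Replacing $\G$ by $\G_n$ does not increase multiplicities, decrease the distances between orbits, or enlarge the conical limit set. So Proposition \ref{count} applies to $\G_n$ and $O\cap\L(\G_n)$ with the same constants. We obtain $N\le C_2\bigl(1+\sup_nb_1^{(2)}(\G_n)\bigr)$. Since $N$ is arbitrary, this is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main_a}]
Suppose that $\G$ is geometrically infinite. By Selberg's Lemma it has a torsion-free subgroup of finite index. This subgroup is finitely generated and geometrically infinite, and has the same limit set. For a non-empty relatively open set $O\subset\L(\G)$, Theorem \ref{main_b} gives
$$2\le\Cdim(O\cap\L_c(\G))\le\Cdim O\le\dim_H\widehat{\mathbf{C}}=2.$$
If $\G$ is geometrically finite and $\L(\G)\ne\widehat{\mathbf{C}}$, then $\Cdim\L(\G)\le\dim_H\L(\G)<2$ by \cite{su,tu}.
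\end{proof}

\begin{thebibliography}{99}
\bibitem{th} W. Thurston, Hyperbolic structures on $3$-manifolds, II: Surface groups and $3$-manifolds which fiber over the circle, E-print: {\tt math.GT/9801045}.
\end{thebibliography}

\end{document}
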